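# Gabbay separation is singly exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every temporal formula with Until and Since is equivalent to a Boolean combination of formulas about the past, the present and the future. We show that this costs only one exponential. A formula with $m$ distinct subformulas has a separated equivalent with $2^{O(m)}$ distinct subformulas, length $2^{O(m^2)}$ and temporal depth $O(m)$. The result holds over all Dedekind-complete time, including $\mathbb N$, $\mathbb Z$ and $\mathbb R$. Consequently LTL with past is only singly exponentially more succinct than LTL, where the best known general translations were at least triply exponential. We also save an exponential in translating counter-free $\omega$-automata to LTL, and obtain singly exponential separation for Metric Temporal Logic.

## 1. Introduction

### Definitions

A *flow* is a nonempty linear order $T$ in which every nonempty subset bounded above has a supremum. A *signal* is a map $w:T\to\Sigma=2^{AP}$. Formulas are built from atoms, Boolean connectives and the strict operators $\mathsf U$ and $\mathsf S$. The formula $\alpha\,\mathsf U\,\beta$ holds at $x$ if $\beta$ holds at some $z>x$ and $\alpha$ holds throughout $(x,z)$. The operator $\mathsf S$ is its mirror image.

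The *size* of a formula is its number of distinct subformulas. Its *length* is the number of nodes of its syntax tree, so $\mathrm{size}\le\mathrm{len}\le2^{\mathrm{size}}$. Its *depth* is the nesting depth of its temporal operators.

Put $K^-\alpha=\neg(\neg\alpha\,\mathsf S\,\top)$. This holds at $z$ iff, for every $x<z$, $\alpha$ holds somewhere in $(x,z)$. Following [3], a *pure future* formula has the form $\alpha\,\mathsf U\,\beta$, where $\alpha$ and $\beta$ use no temporal operators but $\mathsf U$ and $K^-$. Its truth depends only on the strict future. *Pure past* formulas are the mirror images. A formula is *separated* if it is a Boolean combination of atoms, pure future formulas and pure past formulas.

### Previous results

Gabbay proved that every formula can be separated [2, 3]. In particular, past operators can be eliminated at the first position of a word [4]. The cost of these transformations is a long-standing open problem; see Hodkinson and Reynolds [5] and Markey [6]. The best results known to me are the following.

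- **Lower bounds.** Eliminating the past costs $2^{\Omega(m)}$ (Laroussinie, Markey and Schnoebelen [6]). Translating between future and pure-past LTL on finite words also has exponential cost [8].
- **General upper bounds.** In discrete time the best translations go through automata and are at least triply exponential [6, 7]. In 2026, Artale et al. [9] still report triply exponential as the best known bound for translating full LTL to pure-past formulas.
- **Fragments.** Oliveira and Rasga [10] separate a fragment with doubly exponential growth. Artale et al. [9] give a singly exponential translation to the past for the fragment with only "next" and "eventually".
- **Automata.** Boker, Lehtinen and Sickert [11] translate counter-free deterministic $\omega$-automata to LTL with triply exponential length and doubly exponential depth.
- **Real time.** Separation holds over $\mathbb R$ [3], and Hunter, Ouaknine and Worrell [1] proved a metric version. I know of no earlier elementary bound for either.

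### New results

**Theorem 1.** Let $\varphi$ have $n\ge1$ distinct subformulas with main connective $\mathsf U$ or $\mathsf S$. There is a separated formula, equivalent to $\varphi$ at every point of every signal over every flow, with
$$\text{size }\ \mathrm{size}(\varphi)\cdot2^{O(n)},\qquad\text{length }\ \mathrm{len}(\varphi)\cdot2^{O(n^2)},\qquad\text{depth }\ O(n).$$
It can be computed, with shared subformulas, in time polynomial in the size bound.

**Theorem 2.** For input of size $m$, each of the following translations is possible with size $2^{O(m)}$, length $2^{O(m^2)}$ and depth $O(m)$:

1. from LTL with past to future-only LTL, equivalent at the first position of all finite and infinite words;
2. on finite words, from future-only LTL read at the first position to past-only LTL read at the last position, and conversely.

The size bounds in Theorem 1 and Theorem 2(1) are optimal up to the constant in the exponent.

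**Theorem 3.** Over a fixed alphabet, every counter-free deterministic Muller automaton with $q$ states has an equivalent future-only LTL formula of length $2^{2^{O(q)}}$ and depth $2^{O(q)}$.

**Theorem 4.** Over $\mathbb R$, every MTL formula of size $m$ has an equivalent of size $2^{O(m)}$ and length $2^{O(m^2)}$ that is syntactically separated in the sense of [1].

### The idea

Our construction resembles the separation method of Hunter, Ouaknine and Worrell [1, §III], which we use in Section 6. They cut time at a horizon. In the near part, an unbounded operator needs only one bit of outside information. In the distant part, the past is out of reach.

Their horizon is a fixed distance. Ours depends on the signal. For $a\,\mathsf S\,b$, we cut just after the first *reset*, a point satisfying $b\vee\neg a$. Before the cut the formula is constant. After the cut it no longer depends on the past.

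Cutting recursively for all subformulas gives at most $3^n$ kinds of *cells*. The main point is that each cell is built from later cells of the same kind and cells of strictly simpler kinds. Here "simpler" is measured by an integer between $0$ and $n$. The self-reference costs one Until, so the whole recursion has depth $O(n)$.

## 2. Cutting words

List the temporal subformulas of $\varphi$ as $\theta_1,\dots,\theta_n$, with each one after its own subformulas. The index $l$ is *future* if $\theta_l=a_l\,\mathsf U\,b_l$ and *past* if $\theta_l=a_l\,\mathsf S\,b_l$.

Both $a_l$ and $b_l$ are Boolean combinations of atoms and $\theta_1,\dots,\theta_{l-1}$. For a Boolean combination $\chi$ of atoms and $\theta_i$'s, and a bit string $s$, let $\chi[s]$ be the propositional formula obtained by replacing each $\theta_i$ by $s_i$.

A *word of level $l$* is a linear order, possibly empty or infinite, labelled by $\Sigma\times\{0,1\}^l$. The bits are proposed values for $\theta_1,\dots,\theta_l$ and need not be correct. We identify isomorphic words. Products of words are concatenations, possibly over an infinite linearly ordered index set.

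Let $V$ have level $l-1$. Its labels give $a_l$ and $b_l$ truth values at every position. Define:

- $\mathrm{fail}(V)$: some position satisfies $\neg a_l$.
- $\mathrm{out}(V)$: some position satisfies $b_l$, and $a_l$ holds at all earlier positions (if $l$ is future) or at all later positions (if $l$ is past).
- $f_V(c)=\mathrm{out}(V)\vee(c\wedge\neg\mathrm{fail}(V))$, for $c\in\{0,1\}$.

A *reset* is a position satisfying $b_l\vee\neg a_l$. The word $V$ contains a reset iff $\mathrm{fail}(V)\vee\mathrm{out}(V)$. If it does, $f_V$ is constant, and otherwise $f_V$ is the identity. Directly from the definitions,
$$f_{VV'}=f_V\circ f_{V'}\quad(l\text{ future}),\qquad f_{VV'}=f_{V'}\circ f_V\quad(l\text{ past}).\tag{1}$$
This is the familiar view of a temporal operator as a reset automaton [12].

Let $V\langle c\rangle$ be the word of level $l$ obtained by appending one bit to the label of each position $t$. The bit is $f_{V_{>t}}(c)$ if $l$ is future, and $f_{V_{<t}}(c)$ if $l$ is past. Thus $c$ is the information entering $V$ from outside.

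Suppose $l$ is past. Call a position of $V$ *near* if no reset lies strictly before it, and *far* otherwise. This gives a factorisation
$$V\langle c\rangle=\mathrm{near}_c(V)\cdot\mathrm{far}(V),$$
in which $\mathrm{far}(V)$ does not depend on $c$.

For a finite product $V=V_1\cdots V_k$, equation (1) gives
$$V\langle c\rangle=\prod_iV_i\langle c_i\rangle,\qquad c_i=\begin{cases}f_{V_{i+1}\cdots V_k}(c)&l\text{ future},\\ f_{V_1\cdots V_{i-1}}(c)&l\text{ past}.\end{cases}\tag{2}$$
In the past case, split each factor as $\mathrm{near}_{c_i}(V_i)\,\mathrm{far}(V_i)$. Then $\mathrm{near}_c(V)$ consists of those factors $\mathrm{near}_{c_i}(V_i)$ for which $V_1\cdots V_{i-1}$ has no reset, and for these $c_i=c$. The remaining factors make up $\mathrm{far}(V)$.

## 3. Cells

Fix a signal $w$ over a flow $T$.

### Modes

A *mode* of level $l$, for $0\le l<n$, is a string in $\{0,1,\star\}^l$ in which $\star$ occurs only at past indices. Each mode $\tau$ and time $x$ determine a word $W_\tau(x)$ of the same level, called a *cell*.

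For the empty mode, $W_\varepsilon(x)$ is $w$ restricted to $\{t:t>x\}$. For $\tau$ of level $l-1$ and $c\in\{0,1\}$, put
$$\begin{aligned}
&W_{\tau c}(x)=W_\tau(x)\langle c\rangle&&(l\text{ future}),\\
&W_{\tau c}(x)=\mathrm{near}_c(W_\tau(x)),\qquad W_{\tau\star}(x)=\mathrm{far}(W_\tau(x))&&(l\text{ past}).
\end{aligned}$$

### Lists

An *item* of level $l$ is either a mode of level $l$ or a *point item* $\bullet s$ with $s\in\{0,1\}^l$. At time $z$, a mode $\alpha$ denotes $W_\alpha(z)$, and $\bullet s$ denotes the one-letter word $(w(z),s)$.

Order the items of each level by putting point items before modes, and ordering each group lexicographically with $0<1<\star$. A *list* $L$ is a set of items of one level. At time $z$ it denotes the product $[L]$ of its items, in this order. Write $L_{<\alpha}$ and $L_{>\alpha}$ for its items before and after $\alpha$.

Let $L$ have level $l-1$. For $\alpha\in L$, put $c_\alpha=f_{[L_{>\alpha}]}(c)$ if $l$ is future, and $c_\alpha=f_{[L_{<\alpha}]}(c)$ if $l$ is past. We define lists of level $l$, which depend on the time $z$. For future $l$, put
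$$\mathrm{Ext}_c(L)=\{\alpha c_\alpha:\alpha\in L\}.$$
For past $l$, put
$$\begin{aligned}
\mathrm{Ext}_c(L)&=\{\alpha c_\alpha:\alpha\in L\}\cup\{\alpha\star:\alpha\in L\text{ a mode}\},\\
\mathrm{Near}_c(L)&=\{\alpha c:\alpha\in L,\ [L_{<\alpha}]\text{ has no reset}\},\\
\mathrm{Far}(L)&=\mathrm{Ext}_0(L)\setminus\mathrm{Near}_0(L).
\end{aligned}$$
Appending symbols preserves the order of distinct items, and a one-letter word has no far position. So (2) and the remarks after it give
$$[\mathrm{Ext}_c(L)]=[L]\langle c\rangle,\qquad[\mathrm{Near}_c(L)]=\mathrm{near}_c[L],\qquad[\mathrm{Far}(L)]=\mathrm{far}[L].\tag{3}$$

### The list of a mode

We now define a list $L_\tau(z)$ for each mode $\tau$ and time $z$. In discrete time it will express $W_\tau(z-1)$ through the letter at $z$ and the cells at $z$.

Once $L_\tau$ is defined, we use the following notation.

- $\mathrm{loop}_\tau(z)$ means $\tau\in L_\tau(z)$.
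- The *head* $H_\tau(z)$ is the word $[L_\tau(z)\setminus\{\tau\}]$ at time $z$.
- $\mathrm{acc}_\tau=K^-(\mathrm{fail}(H_\tau)\vee\mathrm{out}(H_\tau))$ says that heads containing resets accumulate from the left.
- $e_\tau=\neg K^-\,\mathrm{fail}(H_\tau)$.

The last two matter only in non-discrete time.

Put $L_\varepsilon(z)=\{\bullet,\varepsilon\}$. For $\tau$ of level $l-1$, evaluating everything at $z$, put
$$L_{\tau c}=\begin{cases}\mathrm{Ext}_c(L_\tau)&l\text{ future},\\ \mathrm{Near}_c(L_\tau)&l\text{ past},\end{cases}\qquad
L_{\tau\star}=\begin{cases}\mathrm{Far}(L_\tau)&\text{if }\neg\mathrm{acc}_\tau,\\ \mathrm{Ext}_{e_\tau}(L_\tau)&\text{if }\mathrm{acc}_\tau.\end{cases}$$

**Lemma 5 (descent).** Every mode in $L_\tau(z)$ other than $\tau$ has fewer stars than $\tau$. If $\tau\in L_\tau(z)$, it is the last item.

*Proof.* This is clear for $\varepsilon$. Assume it for $\tau$.

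Each $\alpha\in L_\tau$ contributes at most one item to $L_{\tau c}$, of the form $\alpha d$ with $d$ a bit. If $\alpha\ne\tau$ is a mode, then $\alpha d$ has fewer stars than $\tau c$. If $\alpha=\tau$, then $d=c$. For past $l$ this holds by definition, and for future $l$ it holds because nothing follows $\tau$. The item $\tau c$ is then last.

In $L_{\tau\star}$, a mode $\alpha d$ with $d$ a bit has at most as many stars as $\tau$. So does a mode $\alpha\star$ with $\alpha\neq\tau$. Finally, $\tau\star$ is present iff $\tau\in L_\tau$, and it is then last. ∎

**Lemma 6 (unrolling).** Let $D_\tau(x)=\{z>x:\mathrm{loop}_\tau\text{ holds throughout }(x,z)\}$. Then
$$W_\tau(x)=\prod_{z\in D_\tau(x)}H_\tau(z).$$

*Proof.* For $\varepsilon$, the loop condition always holds and the head at $z$ is the letter $w(z)$.

Assume the statement, at all times, for a mode $\tau$ of level $l-1$. Fix $x$ and write $W=W_\tau(x)$, $D=D_\tau(x)$ and $H=H_\tau$. For $z\in D$, let $R(z)$ be the product of the $H(u)$ with $u\in D$ and $u>z$.

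If $\mathrm{loop}_\tau(z)$ holds, these $u$ form $D_\tau(z)$, so $R(z)=W_\tau(z)$. Otherwise $R(z)$ is empty. In both cases Lemma 5 gives
$$[L_\tau(z)]=H(z)R(z),$$
which is a suffix of $W$.

*Case 1: the mode $\tau c$, with $l$ future.* Here $\mathrm{loop}_{\tau c}=\mathrm{loop}_\tau$, so $D_{\tau c}(x)=D$. By (1) and (3), $H_{\tau c}(z)=H(z)\langle f_{R(z)}(c)\rangle$. By (1), this is exactly the factor of $W\langle c\rangle$ lying over $H(z)$.

*Case 2: the mode $\tau c$, with $l$ past.* Here $H_{\tau c}(z)=\mathrm{near}_c(H(z))$. Also $\mathrm{loop}_{\tau c}(z)$ holds iff $\mathrm{loop}_\tau(z)$ holds and $H(z)$ has no reset. So $D_{\tau c}(x)$ consists of those $z\in D$ for which no earlier factor of $W$ has a reset. The near positions of $W$ are precisely the near positions of these factors, and all of them receive the bit $c$.

*Case 3: the mode $\tau\star$.* Again $\mathrm{loop}_{\tau\star}=\mathrm{loop}_\tau$, so $D_{\tau\star}(x)=D$. For a far position $t$ of $W$, let
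$$Z_t=\{u\in D:H(u)\text{ contains a reset strictly before }t\},\qquad g(t)=\sup Z_t.$$
The set $Z_t$ is nonempty and is bounded above by the index of the factor containing $t$. So $g(t)$ exists and lies in $D$, and $t$ lies in $H(g(t))R(g(t))$. The map $g$ is nondecreasing. It therefore suffices to show that, for each $z\in D$, the restriction of $\mathrm{far}(W)$ to $g^{-1}(z)$ is $H_{\tau\star}(z)$.

By (3), $H_{\tau\star}(z)$ is obtained as follows. Take $(H(z)R(z))\langle e_\tau(z)\rangle$ if $\mathrm{acc}_\tau(z)$ holds, and $\mathrm{far}(H(z)R(z))$ otherwise. Then delete the far positions of $R(z)$. So its positions are those $t$ in $H(z)R(z)$ such that

- (i) no reset of $R(z)$ precedes $t$; and
- (ii) a reset of $H(z)$ precedes $t$, or $\mathrm{acc}_\tau(z)$ holds.

Condition (i) says that $Z_t$ has no element above $z$. Condition (ii) says that $z\in Z_t$, or that $Z_t\cap(x,z)$ is nonempty with supremum $z$. Together they say that $t$ is far in $W$ and $g(t)=z$. So the positions agree.

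It remains to compare the new bits. Let $P=\prod_{x<u<z}H(u)$. By (1), the suffix of $W\langle0\rangle$ over $H(z)R(z)$ is $(H(z)R(z))\langle f_P(0)\rangle$.

If $\mathrm{acc}_\tau(z)$ is false, the positions in question are far in $H(z)R(z)$, so the incoming bit is irrelevant.

If $\mathrm{acc}_\tau(z)$ is true, we check that $f_P(0)=\mathrm{out}(P)$ equals $e_\tau(z)$. When $e_\tau(z)=0$, every position of $P$ is followed by one violating $a_l$, so $\mathrm{out}(P)=0$. When $e_\tau(z)=1$, there is $x'\in[x,z)$ such that $a_l$ holds throughout $\prod_{x'<u<z}H(u)$. This product contains a reset, by $\mathrm{acc}_\tau(z)$. That reset must satisfy $b_l$, so $\mathrm{out}(P)=1$. ∎

## 4. Proof of Theorem 1

### Formulas for cells

Call an item *admissible for $\tau$* if it has the same level as $\tau$ and is a point item, a mode with fewer stars than $\tau$, or $\tau$ itself. By Lemma 5, only admissible items occur in $L_\tau(z)$.

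We construct the following formulas, independently of the signal, using no temporal operators but $\mathsf U$ and $K^-$:

- $M_{\tau,\alpha}$, for $\alpha$ admissible for $\tau$, true at $z$ iff $\alpha\in L_\tau(z)$;
- $\mathit{Fail}_\alpha$ and $\mathit{Out}_\alpha$, true at $z$ iff the word denoted by $\alpha$ at $z$ satisfies $\mathrm{fail}$ and $\mathrm{out}$ respectively.

Below, $\alpha$, $\tau$, $\bullet s$ and $L$ have level $l-1$.

*Points.* Put $\mathit{Fail}_{\bullet s}=\neg a_l[s]$ and $\mathit{Out}_{\bullet s}=b_l[s]$.

*Lists.* Suppose formulas $M_\alpha$ define membership in a time-dependent list $L$. Then
$$\begin{aligned}
\mathrm{fail}[L]&\equiv\bigvee_\alpha(M_\alpha\wedge\mathit{Fail}_\alpha),\\
\mathrm{out}[L]&\equiv\bigvee_\alpha\Big(M_\alpha\wedge\mathit{Out}_\alpha\wedge\bigwedge_{\beta<\alpha}\neg(M_\beta\wedge\mathit{Fail}_\beta)\Big),
\end{aligned}\tag{4}$$
with $\beta>\alpha$ in place of $\beta<\alpha$ if $l$ is past. For $L_\tau$, the indices range over admissible items only. Restricting the range further gives formulas for the sublists before and after a given item. Omitting $\tau$ gives formulas for $\mathrm{fail}(H_\tau)$ and $\mathrm{out}(H_\tau)$.

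*Membership.* Put $M_{\varepsilon,\bullet}=M_{\varepsilon,\varepsilon}=\top$. For a bit $d$, the definitions of Section 3 read as follows.

- $\alpha d\in\mathrm{Ext}_c(L)$ iff $\alpha\in L$ and $d=c_\alpha$.
- $\alpha d\in\mathrm{Near}_c(L)$ iff $\alpha\in L$, $d=c$, and $[L_{<\alpha}]$ has no reset.
- $\alpha d\in\mathrm{Far}(L)$ iff $\alpha\in L$, $[L_{<\alpha}]$ has a reset, and $d=\mathrm{out}[L_{<\alpha}]$.
- A mode $\alpha\star$ lies in $\mathrm{Ext}_c(L)$ and in $\mathrm{Far}(L)$ iff $\alpha\in L$. It never lies in $\mathrm{Near}_c(L)$.

Each condition is a Boolean combination of $M_\alpha$ and a constant number of formulas (4). Together with $\mathrm{acc}_\tau$ and $e_\tau$, these give the membership formulas for $L_{\tau c}$ and $L_{\tau\star}$.

*Modes.* By Lemma 6 we may put
$$\begin{aligned}
\mathit{Fail}_\tau&=\mathrm{loop}_\tau\ \mathsf U\ \mathrm{fail}(H_\tau),\\
\mathit{Out}_\tau&=(\mathrm{loop}_\tau\wedge\neg\mathrm{fail}(H_\tau))\ \mathsf U\ \mathrm{out}(H_\tau)&&(l\text{ future}),\\
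\mathit{Out}_\tau&=\mathrm{loop}_\tau\ \mathsf U\ \big(\mathrm{out}(H_\tau)\wedge\neg(\mathrm{loop}_\tau\wedge\mathit{Fail}_\tau)\big)&&(l\text{ past}),
\end{aligned}\tag{5}$$
where $\mathrm{loop}_\tau=M_{\tau,\tau}$. In the last line, $\mathrm{loop}_\tau\wedge\mathit{Fail}_\tau$ expresses $\mathrm{fail}(R(z))$. All three formulas are pure future.

*Example.* In discrete time, let $\theta_1=a\,\mathsf S\,b$, $\theta_2=\top\,\mathsf U\,(p\wedge\theta_1)$ and $r=b\vee\neg a$. Where $r$ holds, $L_c=\{\bullet c\}$ and $L_\star=\{d,\star\}$, with $d$ the value of $b$. Elsewhere, $L_c=\{\bullet c,c\}$ and $L_\star=\{\star\}$. So $\mathit{Out}_0\equiv\bot$, $\mathit{Out}_1\equiv\neg r\,\mathsf U\,p$ and $\mathit{Out}_\star\equiv\top\,\mathsf U\,(b\wedge\mathit{Out}_1)$.

### The recursion has linear depth

Define the *rank* $\rho(\tau)$ as the level of $\tau$ plus its number of stars. Thus $\rho(\tau)\le2n-2$. Assign the named formulas to layers:

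| Formulas | Layer |
|---|---|
| $\mathit{Fail}_{\bullet s}$, $\mathit{Out}_{\bullet s}$ | $0$ |
| $M_{\tau,\alpha}$ | $3\rho(\tau)+1$ |
| $\mathit{Fail}_\tau$ | $3\rho(\tau)+2$ |
| $\mathit{Out}_\tau$ | $3\rho(\tau)+3$ |

Every definition uses only lower layers. The membership formulas for $\tau c$ and $\tau\star$ use only the $M_{\tau,\alpha}$ and the formulas $\mathit{Fail}_\alpha,\mathit{Out}_\alpha$ for $\alpha$ admissible for $\tau$. Such an $\alpha$ is a point or has rank at most $\rho(\tau)$. In (5), the head involves only points and modes of rank less than $\rho(\tau)$. The construction is therefore well founded, and its correctness follows by induction on layers.

There are at most $2\cdot3^n$ items per level. So each named formula above layer $0$ is obtained by substituting formulas of lower layers into a template of length $O(9^n)$ and temporal depth at most $1$. There are $O(9^n)$ named formulas and at most $6n$ layers. Hence:

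- their total size is $\mathrm{size}(\varphi)\cdot2^{O(n)}$;
- each has length at most $\mathrm{len}(\varphi)\cdot(O(9^n))^{6n}=\mathrm{len}(\varphi)\cdot2^{O(n^2)}$;
- each has depth at most $6n$.

### Recovering the true values

For bit strings $s$ of length less than $n$, define time-dependent lists by $Q_\varepsilon=\{\varepsilon\}$ and $Q_{sc}=\mathrm{Ext}_c(Q_s)$. They contain no point items. By (3), at time $z$,
$$[Q_{s_1\cdots s_k}]=W_\varepsilon(z)\langle s_1\rangle\cdots\langle s_k\rangle.$$
Define their membership formulas as above, and let $O_s$ be the formula (4) for $\mathrm{out}[Q_s]$. Each $O_s$ is a Boolean combination of the pure future formulas (5). This adds $O(n)$ layers and $2^{O(n)}$ named formulas, so the three bounds persist.

Put $\kappa_i=\bot$ for future $i$, and $\kappa_i=b_i\vee(a_i\wedge\theta_i)$ for past $i$. For a bit $c$, let $(\chi{=}c)$ denote $\chi$ if $c=1$ and $\neg\chi$ if $c=0$.

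**Lemma 7.** For every future index $l$,
$$\theta_l\equiv\bigvee_{s\in\{0,1\}^{l-1}}\Big(\bigwedge_{i<l}(\kappa_i{=}s_i)\wedge O_s\Big).\tag{6}$$

*Proof.* Fix $z$ and let $s_i$ be the value of $\kappa_i$ at $z$. We show by induction on $i<l$ that $W_\varepsilon(z)\langle s_1\rangle\cdots\langle s_i\rangle$ carries the true values of $\theta_1,\dots,\theta_i$. Let $V$ be the word for $i-1$, and let $t>z$.

If $i$ is future, the value of $\theta_i$ at $t$ is $\mathrm{out}(V_{>t})=f_{V_{>t}}(0)$, as required.

If $i$ is past, $\theta_i$ holds at $t$ iff it has a witness in $(z,t)$, or $a_i$ holds throughout $(z,t)$ and $\kappa_i$ holds at $z$. This is $f_{V_{<t}}(s_i)$.

So $[Q_s]$ is the correctly labelled strict future of $z$, and $\mathrm{out}[Q_s]$ is the value of $\theta_l$ at $z$. ∎

The reverse of a flow is a flow. The mirror construction therefore gives the analogue of (6) for past $l$, with pure past formulas.

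For $v\in\{0,1\}^n$, let $\Theta_l^v$ be the right side of (6), or of its mirror image, with each $\kappa_i$ replaced by the propositional formula $\kappa_i[v]$. This formula is separated. It agrees with $\theta_l$ wherever $v_1,\dots,v_{l-1}$ are the true values of $\theta_1,\dots,\theta_{l-1}$.

By induction on $l$, the conjunction $\bigwedge_l(\Theta_l^v{=}v_l)$ holds at a point iff $v$ is the true vector of values there. Therefore
$$\varphi\equiv\bigvee_{v\in\{0,1\}^n}\Big(\varphi[v]\wedge\bigwedge_{l\le n}(\Theta^v_l{=}v_l)\Big).$$
The right side is separated, and this last step costs a factor $2^{O(n)}$. All templates are explicit, which gives the time bound. This proves Theorem 1. ∎

## 5. Discrete time

On intervals of $\mathbb Z$, "next $\alpha$" is $\bot\,\mathsf U\,\alpha$, and non-strict Until is $\beta\vee(\alpha\wedge\alpha\,\mathsf U\,\beta)$. The past operators are similar. So a formula of size $m$ in the usual syntax becomes one of size $O(m)$ and length $2^{O(m)}$ in ours. Conversely, strict Until is "next" applied to non-strict Until. Our bounds thus hold for the usual syntax too.

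**Proof of Theorem 2.** In discrete time, $K^-\alpha$ is false at every point other than the first. Inside a pure future formula it may therefore be replaced by $\bot$. The mirror statement holds for pure past formulas.

For (1), separate the formula, make these replacements, and replace each pure past component by $\bot$, its value at the first position.

For (2), let $\psi=\varphi\wedge\neg(\top\,\mathsf S\,\top)$. Then $\varphi$ holds at the first position iff $\psi\vee(\top\,\mathsf S\,\psi)$ holds at the last. Apply the mirror image of (1) to this formula. The converse direction is symmetric. ∎

**Optimality.** We recall the argument of [6], to make clear that it bounds size and not just length. With past operators, a formula of length $O(k)$ says that every position agreeing with the first on $p_1,\dots,p_k$ also agrees with it on $p_0$.

If $\psi$ is a future-only equivalent, then "always $\psi$" says this of every pair of positions. That property requires Büchi automata with at least $2^{2^k}$ states [13]. But "always $\psi$" has a Büchi automaton with $2^{O(\mathrm{size}(\psi))}$ states [14]. Hence $\mathrm{size}(\psi)=2^{\Omega(k)}$. A separated formula yields such a $\psi$ with at most linear growth, so the same bound applies to Theorem 1.

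**Proof of Theorem 3.** We use the holonomy form of the Krohn–Rhodes theorem, as stated in [11, §4.1]. A counter-free semiautomaton with $q$ states is a homomorphic image of a subautomaton of a reset cascade with at most $2^q$ components, each with at most $2^q$ states. In a reset cascade, the input letter and the states of the earlier components determine whether a component keeps its state or is reset, and to which state.

Following [12], we describe the cascade by past formulas. Choose a configuration that maps to the initial state. Encode each component in $q$ bits, so that this configuration is all zeros.

The value of a bit just before the current letter is read is $\neg r\,\mathsf S\,b$. Here $r$ says that its component is reset, and $b$ says that it is reset to a state in which this bit is $1$. Both are Boolean combinations, of length $2^{2^{O(q)}}$, of atoms and bits of earlier components.

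The current state of the automaton is a Boolean function of the bits. Muller acceptance is a Boolean combination of the $q$ statements that a given state occurs infinitely often. We obtain a formula with at most $q2^q+2q$ temporal subformulas. Its length is $(2^{2^{O(q)}})^{2^q+1}=2^{2^{O(q)}}$. Apply Theorem 1 and remove the past as in Theorem 2. ∎

## 6. Metric separation

MTL, interpreted over $\mathbb R$, has operators $\mathsf U_I$ and $\mathsf S_I$. They require the distance to the witness to lie in an interval $I\subseteq(0,\infty)$ with rational or infinite endpoints. We count each operator as one symbol. A formula is *bounded* if all its intervals are bounded.

Write $\Box_I\chi$ for $\neg(\top\,\mathsf U_I\,\neg\chi)$. For rational $d\ne0$, let $\Diamond^d\chi$ say that $\chi$ holds at signed distance exactly $d$.

A formula is *syntactically separated* [1] if it is a Boolean combination of

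- bounded formulas;
- formulas $\Diamond^N\chi$, where the past-reach of $\chi$ is less than $N-1$;
- formulas $\Diamond^{-N}\chi$, where the future-reach of $\chi$ is less than $N-1$.

We need only one property of these reaches. The past-reach is at most the largest sum of right endpoints of $\mathsf S$-intervals along a branch of the syntax tree. The future-reach is bounded symmetrically.

For $p>0$ we have $a\,\mathsf U_{(p,\infty)}\,b\equiv\Box_{(0,p]}a\wedge\Diamond^p(a\,\mathsf U\,b)$. For $[p,\infty)$, add the disjunct $a\,\mathsf U_{\{p\}}\,b$. The same holds for $\mathsf S$. At linear cost in size, we may thus assume that all unbounded operators are plain $\mathsf U$ or $\mathsf S$.

The next lemma applies the extraction rules of [1, §III] to all operators at once, with one horizon per operator.

**Lemma 8.** Let $\psi$ be such a formula, with unbounded temporal subformulas $\theta_1,\dots,\theta_n$ listed as in Section 2, and let $P>0$. There are rationals $d_l$, with $d_l>P$ for future $l$ and $d_l<-P$ for past $l$, such that, writing $B_l=\Diamond^{d_l}\theta_l$,
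$$\psi\equiv\bigvee_{v\in\{0,1\}^n}\Big(\bigwedge_{i\le n}(B_i{=}v_i)\wedge\psi^v\Big),\tag{7}$$
$$\Diamond^{d_l}\chi\equiv\bigvee_{v\in\{0,1\}^{l-1}}\Big(\bigwedge_{i<l}(B_i{=}v_i)\wedge\Diamond^{d_l}\chi^v\Big).\tag{8}$$
In (8), $\chi$ is any Boolean combination of subformulas of $\psi$ that contains no $\theta_i$ with $i\ge l$. The formulas $\psi^v$ and $\chi^v$ are bounded. Passing to them multiplies size by $O(1)$ and length by $2^{O(n)}$.

*Proof.* Choose an integer $C>P$ exceeding the sum of the right endpoints of the bounded operators of $\psi$. Put $N_l=4^{n-l}C$ and $d_l=\pm N_l$. Define $\chi^v$ by replacing, from the inside out, each future $\theta_l$ by
$$\theta_l^v=(a_l^v\ \mathsf U_{(0,2N_l]}\ b_l^v)\vee(v_l\wedge\Box_{(0,2N_l]}a_l^v),$$
and each past $\theta_l$ by the mirror image. The size and length bounds are immediate.

Fix $x$, and let $v_i$ be the value of $B_i$ at $x$. We show by induction that $\theta_l^v$ agrees with $\theta_l$ within distance $N_l$ of $x$.

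For $i<l$ we have $N_i\ge3N_l+C$. So the induction hypothesis implies that every $\chi$ as in (8) agrees with $\chi^v$ within distance $3N_l$ of $x$. This proves (8), and it applies in particular to $a_l$ and $b_l$.

Let $l$ be future and $|t-x|\le N_l$. The horizon $h=x+N_l$ lies in $[t,t+2N_l]$. The first disjunct of $\theta_l^v$ says that $\theta_l$ has a witness in $(t,t+2N_l]$. A later witness makes $a_l$ true on $(t,t+2N_l]$ and $\theta_l$ true at $h$, which gives the second disjunct. Conversely, the second disjunct gives $a_l$ on $(t,h]$ and $\theta_l$ at $h$, hence $\theta_l$ at $t$. The past case is symmetric.

Since every $N_l\ge C$, the formulas $\psi^v$ and $\psi$ agree at $x$. This proves (7). ∎

**Proof of Theorem 4.** We apply Lemma 8 twice.

First apply it to the input formula, with $P=1$. For future $l$,
$$B_l\equiv(\Diamond^{d_l}a_l)\ \mathsf U\ (\Diamond^{d_l}b_l),$$
and likewise with $\mathsf S$ for past $l$. Rewrite both arguments by (8), successively for $l=1,\dots,n$, and substitute into (7).

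The result $\psi'$ has $O(m)$ unbounded temporal subformulas, none of them inside a bounded operator. It is built in $O(m)$ layers from templates of length $2^{O(m)}$. So it has size $2^{O(m)}$ and length $2^{O(m^2)}$.

Now treat the maximal bounded subformulas of $\psi'$ as atoms, and apply Lemma 7 and its mirror image to $\psi'$. Over $\mathbb R$ we can write $K^-\alpha$ as $\neg(\neg\alpha\,\mathsf S_{(0,1)}\top)$. Then every $O_s$ has finite past-reach, and every mirror formula has finite future-reach. Choose $P$ exceeding all these reaches by more than $1$.

Apply Lemma 8 to $\psi'$ with this $P$, obtaining new $d_l$ and $B_l$. For future $l$, (6) gives
$$B_l\equiv\bigvee_s\Big(\bigwedge_{i<l}(\Diamond^{d_l}\kappa_i{=}s_i)\wedge\Diamond^{d_l}O_s\Big).$$
Each $\Diamond^{d_l}O_s$ has the required distant form. By (8), each $\Diamond^{d_l}\kappa_i$ is a Boolean combination of bounded formulas and $B_1,\dots,B_{l-1}$. Past indices are symmetric.

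By induction, every $B_l$ has a syntactically separated equivalent, and by (7) so does $\psi'$. This stage uses $O(m)$ layers of Boolean templates of length $2^{O(m)}$. They are applied to $2^{O(m)}$ formulas, each of size $2^{O(m)}$ and length $2^{O(m^2)}$. The stated bounds follow. ∎

## 7. What remains

The worst-case cost of separation, and of eliminating the past, is $2^{\Theta(m)}$ in size. In length it is also singly exponential, but the exponent is determined only to lie between $\Omega(m)$ and $O(m^2)$. Unlike the construction of [11], Theorem 3 is not claimed to preserve syntactic classes such as safety.
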